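\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\WA}{\mathsf{A}}
\newcommand{\WM}{\mathsf{M}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\size}{\mathsf{s}}
\newcommand{\wh}{\widehat}

\title{On simulating quantum Spin Glasses\\ using aggregate influences}
\author{Claude}
\date{Autonomous unpublished manuscript}

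\begin{document}

\begin{abstract}
{\em Quantum spin-glasses} are local Hamiltonians with random couplings. They are basic models of disordered quantum matter, and test cases for quantum advantage in thermal problems. We ask at which temperatures a classical computer can simulate them.

The known polynomial-time algorithms need the inverse temperature $\beta$ to be below the reciprocal of the largest total interaction at a site. For degree $d$ this means $\beta=O(1/d)$. It forces $\beta\to0$ when the couplings are Gaussian or the graph is $G(n,d/n)$. The natural scale for a spin-glass, however, is $1/\sqrt d$.

We reach this scale. Take arbitrary $k$-local interactions with independent centred couplings, arbitrary one-site fields, and $\beta\le c_k/\sqrt d$. For typical couplings, we give a deterministic, fully polynomial approximation scheme for the partition function and for thermal expectations. The hypergraph of interactions can be any hypergraph of maximum degree $d$, or a typical random one of expected degree $d$. This covers the Heisenberg and transverse-field spin-glasses on lattices and on $G(n,d/n)$, as well as the sparse SYK model. In the same range, we prove exponential decay of correlations. For diagonal interactions, we also sample the outcome of measuring the Gibbs state.

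Our analysis adapts the {\em aggregate influences} and {\em path weights} that Efthymiou and Zampetakis used for classical Glauber dynamics. Here they control the error of a cavity recursion, which needs no zero-free region for the partition function.
\end{abstract}

\maketitle

\section{Introduction}

{\em Quantum spin-glasses} are many-body systems whose interactions are local, random and, in general, non-commuting. They have been studied in physics since the work of Bray and Moore \cite{BM80}. More recently, random local Hamiltonians have been proposed as instances on which quantum algorithms might outperform classical ones, e.g., see \cite{ACKK}. To assess such proposals, one has to know at which temperatures the problem is classically easy.

We consider a set $V$ of $n$ qubits, called {\em sites}, and a Hamiltonian
\begin{align}\label{eq:H}
H=\sum\nolimits_{v\in V} f_v+\sum\nolimits_{a\in\cA}J_a\, h_a\enspace.
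\end{align}
Each {\em field} $f_v$ is a Hermitian operator on site $v$. Each {\em term} $a\in\cA$ has a non-empty support $S_a\subseteq V$ of size at most $k$, and a Hermitian operator $h_a$ on $S_a$ with $\|h_a\|\le1$. The {\em couplings} $J_a$ are independent random variables, and everything else is fixed in advance. At inverse temperature $\beta>0$, the partition function and the thermal expectation of an observable $O$ are
\begin{align*}
Z=\tr e^{-\beta H} &&\text{and}&& \langle O\rangle=Z^{-1}\tr\big(Oe^{-\beta H}\big)\enspace.
\end{align*}
Taking $h_{\{u,v\}}=\sigma^z_u\sigma^z_v$ and $f_v\propto\sigma^x_v$ gives the transverse-field Edwards-Anderson model on a lattice, and the quantum Viana-Bray model on $G(n,d/n)$. Taking $h_{\{u,v\}}=\frac13\vec\sigma_u\cdot\vec\sigma_v$ gives the Heisenberg spin-glass. The sparse Sachdev-Ye-Kitaev (SYK) model \cite{XSSS} is a fermionic example.

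There is a rich algorithmic theory for {\em worst-case} Hamiltonians at high temperature. Harrow, Mehraban and Soleimanifar \cite{HMS} approximate $Z$ in quasi-polynomial time, and Mann and Helmuth \cite{MH} do so in polynomial time. Crosson and Slezak \cite{CS} treat transverse-field Ising models, while Yin and Lucas \cite{YL} sample measurement outcomes. The Gibbs state itself is prepared in \cite{BLMT,RFA}. All these results need $\beta\cdot\max_v\sum_{a:v\in S_a}|J_a|$ to be at most a constant. In the worst case this is unavoidable unless $\mathrm{NP}=\mathrm{RP}$, already for the classical antiferromagnet \cite{SS}.

For a spin-glass, this requirement has two shortcomings. First, it is dictated by the single worst site. With Gaussian couplings, or on $G(n,d/n)$, it only allows $\beta=o(1)$. Second, it ignores cancellations. Even for $\pm1$ couplings and maximum degree $d$ it stops at $\beta=O(1/d)$, whereas the spin-glass transition of the classical model on $G(n,d/n)$ occurs at $\beta\approx1/\sqrt d$ \cite{GT}. This leads to the following problem.
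\begin{quote}
{\em Can sparse quantum spin-glasses be simulated classically, in polynomial time, at a temperature that depends only on the typical degree $d$? Is this possible up to $\beta$ of order $1/\sqrt d$?}
\end{quote}
We answer both questions affirmatively. To our knowledge, neither answer was known for non-commuting interactions.

For the {\em classical} Ising spin-glass on $G(n,d/n)$, both steps have been taken. Efthymiou and Zampetakis \cite{EZ24} proved rapid mixing of Glauber dynamics for Gaussian couplings and $\beta=O(1/d)$. Liu, Mohanty, Rajaraman and Wu \cite{LMRW} reached order $1/\sqrt d$ for $\pm1$ couplings, and \cite{EZ26} reached $1/(4\sqrt d)$ for Gaussian ones. These constants are better than ours, but the proofs rely on the Gibbs measure being a probability distribution over spin configurations.

For {\em mean-field} models, quasi-polynomial algorithms follow from zero-freeness of $Z$. See Bencs, Huang, Lee, Liu and Regts \cite{BHLLR} for classical spin-glasses, and Zlokapa \cite{Zlo} for the SYK model. In the sparse setting, there need not be any zero-free disc of constant radius. For instance, $G(n,d/n)$ with Gaussian couplings typically has an isolated edge with $|J_a|\ge\sqrt{\log n}$. In the zero-field Ising case, this edge contributes a factor $\cosh(\beta J_a)$ to $Z$, which vanishes at a complex $\beta$ of size $O(1/\sqrt{\log n})$.

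Our starting point is the key idea of \cite{EZ24}, which in turn develops \cite{DFFV,Eft14,EHSV}. Each site is measured by its {\em aggregate influence} and receives a corresponding weight. Heavy sites are tolerated, since weights multiply along paths and the light sites of a path pay for the heavy ones. In \cite{EZ24} this scheme drives a path coupling argument. We use it to bound the error of a truncated recursion.

Several other ingredients have a history. Counting by truncated recursions goes back to Weitz \cite{Weitz} and to Bayati et al.\ \cite{BGKNT}. Removing one site from a quantum system is the cavity method of \cite{LSS,KRSZ}, and our bookkeeping for it follows the Kirkwood-Salsburg equations \cite{Ruelle}. Von Dreifus, Klein and Perez \cite{DKP} used bounds at real parameters in place of analyticity for classical disordered systems. Mean-square estimates for classical spin-glasses appear in Fr\"ohlich and Zegarli\'nski \cite{FZ} and, recently, in Pei \cite{Pei}.

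\subsection{Results}

Two sites are {\em adjacent} if the support of some term contains both. Distances and connectivity refer to this relation. We write $\deg(v)$ for the number of terms whose support contains $v$.

\begin{definition}[$(d,L)$-Sparse Hypergraph]
For $d\ge1$ and $L\ge0$, the hypergraph $(S_a)_{a\in\cA}$ is {\em $(d,L)$-sparse} if every connected set $B\subseteq V$ satisfies $\sum_{v\in B}\deg(v)\le d(|B|+L)$.
\end{definition}

A hypergraph of maximum degree $d$ is $(d,0)$-sparse. With $L=\log n$, the degrees can be unbounded.

\begin{condition}\label{cond}
The hypergraph is $(d,L)$-sparse. The couplings are independent, with $\Exp e^{|J_a|}\le3$ for all $a$. Moreover, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\Exp J_a=0$ for all $a$, and $\beta\le 1/(70k\sqrt d)$;
\item $\beta\le 1/(400k^2d)$.
\end{enumerate}
\end{condition}

Case (a) includes standard Gaussian and uniform $\pm1$ couplings. Case (b) includes deterministic couplings in $[-1,1]$. There is no restriction on the fields. The {\em size} of an instance is $\size=n+|\cA|+\beta\sum_v\|f_v\|+\beta\sum_a|J_a|$, and real inputs can be read to any desired precision. An {\em observable} is a Hermitian operator of norm at most $1$ that does not depend on the couplings.

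\begin{theorem}\label{thm:main}
There is a deterministic classical algorithm such that, under Condition \ref{cond} and for any $\delta\in(0,1)$, the following holds with probability at least $1-\delta$ over the couplings:

For every $\varepsilon\in(0,1)$, the algorithm outputs $\wh Z$ with $|\log\wh Z-\log Z|\le\varepsilon$, in time
\begin{align}\label{eq:time}
\poly(\size)\cdot\left(\frac{2^Ln}{\varepsilon\delta}\right)^{O(k+\log d)}\enspace.
\end{align}
For any observable $O$ on $\ell$ sites, the same is true for approximating $\langle O\rangle$ within additive error $\varepsilon$, with $2^{\ell(L+1)}$ in place of $2^Ln$.
\end{theorem}

For fixed $k,d$ and $L=O(\log n)$, this is a fully polynomial-time approximation scheme (FPTAS). Let $G_k(n,d)$ be the random hypergraph that contains each $k$-set independently with probability $d/\binom{n-1}{k-1}$. We place one term on each hyperedge.

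\begin{corollary}\label{cor:random}
Fix $k\ge2$ and $d\ge1$. Consider \eqref{eq:H} on $G_k(n,d)$, with $\|f_v\|\le\poly(n)$ and independent couplings such that $\Exp e^{|J_a|}\le3$. Suppose that the couplings are centred and $\beta\le1/(160k^2\sqrt d)$, or that $\beta\le1/(2000k^4d)$. Then the algorithm is an FPTAS for $Z$, with probability $1-O(1/n)$ over the hypergraph and the couplings.
\end{corollary}

When the interactions are diagonal we can also sample. The fields remain arbitrary, so this covers all transverse-field Ising spin-glasses, including those with $k$-spin interactions.

\begin{theorem}\label{thm:sampling}
Assume Condition \ref{cond}, and that every $h_a$ is diagonal in the computational basis. With probability at least $1-\delta$ over the couplings, for every $\varepsilon\in(0,1)$, a randomised classical algorithm with running time \eqref{eq:time} samples within total variation distance $\varepsilon$ from $p(s)=\langle s|e^{-\beta H}|s\rangle/Z$.
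\end{theorem}

Our last result is structural. For a random variable $Y$, we write $\|Y\|_2=(\Exp Y^2)^{1/2}$.

\begin{theorem}\label{thm:decay}
Assume Condition \ref{cond}. Let $O,O'$ be observables with supports $T,T'$, and let $r\ge0$ be an integer.
\begin{enumerate}
\item Obtain $H'$ from $H$ by deleting a fixed set of terms, none of which is contained in the ball of radius $r$ around $T$. Then $\|\langle O\rangle_H-\langle O\rangle_{H'}\|_2\le 2\cdot2^{-r+|T|(L+1)/k}$.
\item If the distance between $T$ and $T'$ exceeds $2r+1$, then
\begin{align*}
\|\langle OO'\rangle-\langle O\rangle\langle O'\rangle\|_2\le6\cdot2^{-r+(|T|+|T'|)(L+1)/k}\enspace.
\end{align*}
\end{enumerate}
\end{theorem}

In particular, for a nearest-neighbour quantum spin-glass on $\mathbb Z^D$ with $\beta\le c/\sqrt D$, the Gibbs states on growing boxes converge almost surely, and correlations decay exponentially in mean square.

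We add three remarks. First, the order $1/\sqrt d$ is optimal in Theorem \ref{thm:decay}. We show in Section \ref{sec:optimal} that its conclusion can fail at $\beta=48/\sqrt d$. We do not claim computational hardness there, and our constants are not sharp.

Second, Theorems \ref{thm:main} and \ref{thm:decay} and Corollary \ref{cor:random} also hold when the sites are Majorana modes, $f_v=0$, and all terms and observables are even. The proofs use the tensor product structure only through two facts: operators with disjoint supports commute, and the normalised trace of their product factorises. Both are true for even fermionic operators. Hence the sparse SYK model is covered.

Third, $d$ may grow with $n$. For dense models, such as SYK or the quantum Sherrington-Kirkpatrick model, Condition \ref{cond} allows a constant temperature in the usual normalisation, but \eqref{eq:time} is then only quasi-polynomial. We do not address the preparation of the Gibbs state on a quantum computer.

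\section{Approach}

This section explains the proof informally. Put $x_a=-\beta J_a$.

\subsection{Aggregate Influence}
To remove a site $v$, we expand the Gibbs weight in the couplings $x_a$ of the terms at $v$. The coefficients are correlators of the system without these terms. We approximate them recursively, so their errors enter multiplied by monomials in the $x_a$'s.

A worst-case analysis would now lose a factor of order $\sum_a|x_a|\approx\beta d$. However, the errors are {\em independent} of the couplings that we have just removed. In mean square, only the moments of these couplings matter. We therefore define the influence of a term through the numbers $|\Exp x_a^j|$, $j\ge1$. For centred couplings it is of order $\beta^2$. The aggregate influence $\WA(v)$, which is the sum over the terms at $v$, is then of order $\beta^2\deg(v)$.

\subsection{Path Weights}
After a suitable rescaling, removing $v$ multiplies the error by a weight $\WM(v)$ that depends only on $\WA(v)$. A site of degree at most $d$ is {\em light}, i.e., $\WM(v)\le1$. A site of large degree is {\em heavy}, and its weight can be exponential in its degree.

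No site is removed twice along a path of the recursion, and the removed sites form a connected set. So it suffices to bound the product of the weights over connected sets. In a $(d,\log n)$-sparse hypergraph this product is at most polynomial in $n$. It can be absorbed by running the recursion for $O(\log n)$ more levels.

\subsection{Block Construction}
The blocks of \cite{EZ24} form a fixed partition into tree-like sets, which may contain a small power of $n$ vertices. This is harmless for classical spins, but we cannot diagonalise a Hamiltonian on that many qubits. Instead, each path of the recursion grows its own block of $O(\log n)$ sites. Once the block is cut off from the other sites, we solve it by linear algebra.

\subsection{Stability of the Recursion}
Every step of the recursion is a ratio, and near a heavy site the denominator need not be close to $1$. Two facts that hold at all real temperatures replace zero-freeness. By H\"older's inequality, every correlator lies in $[-1,1]$. By convexity, the denominator is at least the exponential of a linear form in the removed couplings. The algorithm enforces both facts on its estimates.

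\section{Basic Notions}\label{sec:basic}

\subsubsection*{Gibbs state \& Correlators:}
For $R\subseteq V$, we delete the terms that meet $R$ and keep all the fields. That is, we let
\begin{align*}
K_R=-\beta\sum\nolimits_{v\in V} f_v+\sum\nolimits_{a:\,S_a\cap R=\emptyset}x_ah_a &&\text{and}&& Z_R=\tr e^{K_R}\enspace.
\end{align*}
Thus $Z_\emptyset=Z$ and $Z_V=\prod_v\tr e^{-\beta f_v}$.

Fix an observable $O$ with support $T$. We give it an extra index $o$, with $S_o=T$. A {\em multi-index} $\bfm$ has entries $m_a\in\{0,1,2,\dots\}$ for $a\in\cA$, and an entry $m_o\in\{0,1\}$. We write $\bfe_a$ and $\bfe_o$ for the unit vectors. The {\em correlator} of $\bfm$ is
\begin{align}\label{eq:corr}
c(\bfm,R)=\frac1{Z_R}\Big(\prod_{a\in\cA}\partial_{z_a}^{m_a}\Big)\tr\Big(O^{m_o}\exp\Big(K_R+\sum_{a\in\cA}z_ah_a\Big)\Big)\Big|_{z=0}\enspace.
\end{align}
In particular, $c(0,R)=1$ and $c(\bfe_o,\emptyset)=\langle O\rangle$. Let $S(\bfm)$ be the union of the supports of the indices with a positive entry. The {\em open} sites of $(\bfm,R)$ are those in $U(\bfm,R)=S(\bfm)\setminus R$.

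For $v\notin R$, let $E(v,R)$ be the set of terms whose support contains $v$ and avoids $R$. The letter $\bfn$ always denotes a multi-index supported on such a set. We use the usual notation $|\bfn|$, $\bfn!$ and $x^{\bfn}$.

\begin{lemma}\label{lem:cavity}
For all real couplings and all $\bfm$ and $R$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item The correlator $c(\bfm,R)$ is real and lies in $[-1,1]$.
\item If $U(\bfm,R)=\emptyset$, then $c(\bfm,R)=w(\bfm)$, where $w(\bfm)$ is the value of \eqref{eq:corr} for the system that consists of the sites in $S(\bfm)$, with their fields and with zero couplings.
\item Let $v\notin R$ and $R'=R\cup\{v\}$. With $\bfn$ supported on $E(v,R)$, put
\begin{align*}
N=\sum_{\bfn}\frac{x^{\bfn}}{\bfn!}\,c(\bfm+\bfn,R')\enspace,&&
D=\sum_{\bfn}\frac{x^{\bfn}}{\bfn!}\,c(\bfn,R')\enspace,&&
X=\sum_{a\in E(v,R)}x_a\,c(\bfe_a,R')\enspace.
\end{align*}
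Then $c(\bfm,R)=N/D$, and $D=Z_R/Z_{R'}\ge e^X$.
\end{enumerate}
\end{lemma}

We write $D(v,R)$ for $D$ when the arguments matter. The lemma is proved in Section \ref{sec:cavity}.

\subsubsection*{Aggregate Influences:}
The {\em influence} of a term $a$ and the {\em aggregate influence} of a site $v$ are
\begin{align*}
\Gamma_a=\sum_{j\ge1}\frac{12^j}{j!}\,\big|\Exp x_a^j\big| &&\text{and}&& \WA(v)=\sum_{a:\,v\in S_a}\Gamma_a\enspace.
\end{align*}
For a symmetric coupling, $\Gamma_a=\Exp\cosh(12\beta J_a)-1$. We always assume that $\Gamma_a<\infty$, which implies $\Exp e^{12|x_a|}<\infty$.

\subsubsection*{Weighting-Scheme:}
We assign weights to sites and to sets of sites.

\begin{definition}[Site-Weight]
The {\em weight} of a site $v$ is
\begin{align*}
\WM(v)=2^{-1/k}\exp\Big(\tfrac12\WA(v)+2\sqrt{\WA(v)}\Big)\enspace.
\end{align*}
\end{definition}

\begin{definition}[Block-Weight]
For $T\subseteq V$, a set $B\subseteq V$ is a {\em $T$-block} if each of its connected components meets $T$. The empty set is a $T$-block. We let $\WM(B)=\prod_{v\in B}\WM(v)$, and we let $\WW(T)$ be the maximum of $\WM(B)$ over all $T$-blocks $B$.
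\end{definition}

Note that a $T$-block remains one if we add a site of $T$, or a site adjacent to the block.

\section{Light Blocks \& Other Structural Properties}

We first show that, in any block, the light sites compensate for the heavy ones.

\begin{proposition}\label{prop:light}
Under Condition \ref{cond}, every $T$-block $B$ satisfies $\sum_{v\in B}\deg(v)\le d(|B|+|T|L)$. Moreover, $\WW(T)\le2^{|T|L/k}$.
\end{proposition}

\begin{proof}
The first claim holds because $B$ has at most $|T|$ components.

We have $12\beta\le1$ and $\sum_{j\ge1}\Exp|J_a|^j/j!\le2$. Hence $\Gamma_a\le2(12\beta)^2$ in case (a), and $\Gamma_a\le 24\beta$ in case (b). In both cases $\Gamma_a\le1/(16k^2d)$. With $b=|B|+|T|L$, the first claim and the Cauchy-Schwarz inequality give
\begin{align*}
\sum\nolimits_{v\in B}\WA(v)\le\frac b{16k^2} &&\text{and}&& \sum\nolimits_{v\in B}\sqrt{\WA(v)}\le\frac b{4k}\enspace.
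\end{align*}
Since $\frac1{32}+\frac12<\log2$, we get $\log\WM(B)\le(b-|B|)(\log2)/k$, as required.
\end{proof}

Random hypergraphs belong to the family that we consider. Estimates of this type are known for $G(n,d/n)$, e.g., see \cite{FR}. For completeness, we give a proof in Section \ref{sec:sparse}.

\begin{theorem}\label{thm:sparse}
For $k\ge2$ and $d\ge1$, the hypergraph $G_k(n,d)$ is $(5k^2d,\log n)$-sparse with probability at least $1-1/n$.
\end{theorem}

\section{Accuracy of the Block Recursion}\label{sec:recursion}

Fix an order on the sites. For an integer {\em budget} $t$, the estimate $\wh c_t(\bfm,R)$ is computed as follows.
\begin{enumerate}
\item If $t\le0$, return $0$.
\item Otherwise, if $U(\bfm,R)=\emptyset$, return $w(\bfm)$.
\item Otherwise, let $v$ be the first site of $U(\bfm,R)$ and let $R'=R\cup\{v\}$. Compute
\begin{align*}
\wh N&=\sum_{\bfn}\frac{x^{\bfn}}{\bfn!}\,\wh c_{t-|\bfn|}(\bfm+\bfn,R')\enspace,&
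\widetilde D&=\sum_{\bfn}\frac{x^{\bfn}}{\bfn!}\,\wh c_{t-|\bfn|}(\bfn,R')\enspace,\\
\wh X&=\sum_{a\in E(v,R)}x_a\,\wh c_{t-1}(\bfe_a,R')\enspace,&
\wh D&=\max\big\{\widetilde D,\,e^{\wh X}\big\}\enspace,
\end{align*}
where $\bfn$ is supported on $E(v,R)$. Return the point of $[-1,1]$ closest to $\wh N/\wh D$.
\end{enumerate}
Only the indices with $|\bfn|<t$ contribute, and the recursion ends because $R$ grows. The quantity $\wh D=\wh D_t(v,R)$ does not depend on $\bfm$, and we use it for any $v\notin R$ and $t\ge1$. Two properties follow by induction. The estimate $\wh c_t(\bfm,R)$ lies in $[-1,1]$. Like $c(\bfm,R)$, it depends only on the couplings of terms that avoid $R$.

The next theorem is the core of the paper. It makes no assumption on the hypergraph.

\begin{theorem}\label{thm:accuracy}
Suppose that the couplings are independent and have finite influences. For every observable $O$ with support $T$, all $v\notin R$, and all $t\ge1$, we have
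\begin{align}
\big\|\wh c_t(\bfe_o,\emptyset)-\langle O\rangle\big\|_2&\le2^{-t+|T|/k}\cdot\WW(T)\enspace,\label{eq:accO}\\
\big\|\log\wh D_t(v,R)-\log D(v,R)\big\|_2&\le3\cdot2^{-t}\cdot\WW(\{v\})\enspace.\label{eq:accD}
\end{align}
\end{theorem}

We prove Theorem \ref{thm:accuracy} in Section \ref{sec:accuracy}. The cost of the recursion is bounded in Section \ref{sec:cost}, as follows.

\begin{proposition}\label{prop:cost}
On a $(d,L)$-sparse hypergraph, $\wh c_t(\bfe_o,\emptyset)$ can be computed within additive error $2^{-t}$ in time $\poly(\size)\cdot\exp\big(O((k+\log d)t+|T|(L+1))\big)$. The same holds for $\log\wh D_t(v,R)$, with $T=\{v\}$.
\end{proposition}

\section{Counting \& Correlation Decay - Proofs of Theorems \ref{thm:main} and \ref{thm:decay}}\label{sec:mainproof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $v_1,\dots,v_n$ be the sites and let $R_i=\{v_1,\dots,v_{i-1}\}$. By Lemma \ref{lem:cavity}(c), we have $\log Z=\log Z_V+\sum_i\log D(v_i,R_i)$. Define
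\begin{align*}
F_t=\log Z_V+\sum\nolimits_i\log\wh D_t(v_i,R_i)\enspace.
\end{align*}
Theorem \ref{thm:accuracy} and Proposition \ref{prop:light} give $\Exp|F_t-\log Z|\le3n2^{L-t}$. Therefore
\begin{align*}
\Exp\sum\nolimits_{t\ge1}2^{t/2}\,|F_t-\log Z|\le8n2^L\enspace.
\end{align*}
By Markov's inequality, with probability at least $1-\delta$ we have $|F_t-\log Z|\le8n2^{L-t/2}/\delta$ for all $t$ simultaneously. Take $t=\lceil2\log_2(16n2^L/(\varepsilon\delta))\rceil$. This error is then at most $\varepsilon/2$, and so is the total rounding error. Proposition \ref{prop:cost} gives the running time.

For an observable, the argument is the same. It starts from the bound
\begin{align}\label{eq:obs}
\big\|\wh c_t(\bfe_o,\emptyset)-\langle O\rangle\big\|_2\le2^{-t+|T|(L+1)/k}\enspace,
\end{align}
which follows from \eqref{eq:accO} and Proposition \ref{prop:light}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
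Condition on a hypergraph that satisfies the conclusion of Theorem \ref{thm:sparse}. Then Condition \ref{cond} holds with parameters $(5k^2d,\log n)$. By Markov's inequality, $\size\le\poly(n)$ with probability at least $1-1/n$. Now apply Theorem \ref{thm:main} with $\delta=1/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
The case $r=0$ is trivial, so let $r\ge1$. Follow a path of the recursion for $\wh c_r(\bfe_o,\emptyset)$. Each step with $\bfn\ne0$ uses at least one unit of budget, and it only adds terms that contain an open site. Hence, after $j$ units have been used, $S(\bfm)$ lies within distance $j$ of $T$. Calls with $j\ge r$ return $0$. So the estimate depends only on couplings of terms contained in the ball of radius $r$ around $T$.

Deleting a term amounts to setting its coupling to zero, which preserves Condition \ref{cond}. Thus $H$ and $H'$ have the same estimate, and \eqref{eq:obs} applies to both. This proves (1).

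For (2), let $H'$ keep only the terms contained in the union of the balls of radius $r$ around $T$ and $T'$. These balls are disjoint and non-adjacent, so $\langle OO'\rangle_{H'}=\langle O\rangle_{H'}\langle O'\rangle_{H'}$. Apply (1) to each of $OO'$, $O$ and $O'$, and recall that all expectations lie in $[-1,1]$.
\end{proof}

\section{Proof of Theorem \ref{thm:accuracy}}\label{sec:accuracy}

We need two lemmas. The first one shows that the aggregate influence governs a single step. The factor $G$ in it is only needed for sampling, and in this section $G=1$.

\begin{lemma}\label{lem:step}
Let $E$ be a set of terms that contain $v$, and let $\bfn$ range over the multi-indices supported on $E$. Let $u_a,u'_a,g_{\bfn},y_{\bfn}$ be random variables that are jointly independent of $(x_a)_{a\in E}$. Suppose that $|u_a|,|u'_a|,|g_{\bfn}|\le1$ and $\|y_{\bfn}\|_2\le4^{|\bfn|}$. Put
\begin{align*}
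Y=e^{-\sum_{a\in E} u_ax_a}\sum_{\bfn}\frac{x^{\bfn}}{\bfn!}\,y_{\bfn} &&\text{and}&& G=e^{-\sum_{a\in E} u'_ax_a}\sum_{\bfn}\frac{x^{\bfn}}{\bfn!}\,g_{\bfn}\enspace.
\end{align*}
Then $|\Exp[GY^2]|\le e^{\WA(v)}$. If $y_0=0$, then $|\Exp[GY^2]|\le e^{\WA(v)}-1$.
\end{lemma}

\begin{proof}
Expand the exponentials to write
\begin{align*}
GY^2=\sum_{\bfn_1,\dots,\bfn_5}\frac{(-2u)^{\bfn_1}\,y_{\bfn_2}\,y_{\bfn_3}\,(-u')^{\bfn_4}\,g_{\bfn_5}}{\bfn_1!\cdots\bfn_5!}\cdot x^{\bfn_1+\dots+\bfn_5}\enspace.
\end{align*}
Each numerator is independent of $(x_a)_{a\in E}$. By the Cauchy-Schwarz inequality, its expected absolute value is at most $2^{|\bfn_1|}4^{|\bfn_2|}4^{|\bfn_3|}$. Note that $2+4+4+1+1=12$. Since $\Exp e^{12|x_a|}<\infty$, we may take expectations term by term. The independence of the couplings and the multinomial theorem give
\begin{align*}
\big|\Exp[GY^2]\big|\le\sum_{\bfn}\frac{12^{|\bfn|}}{\bfn!}\prod_{a\in E}\big|\Exp x_a^{n_a}\big|=\prod_{a\in E}(1+\Gamma_a)\le e^{\WA(v)}\enspace.
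\end{align*}
If $y_0=0$, the term with $\bfn_1=\dots=\bfn_5=0$ is absent. That term contributed exactly $1$ to the bound.
\end{proof}

The second lemma is deterministic, and it explains the maximum in the definition of $\wh D$.

\begin{lemma}\label{lem:floor}
Let $D\ge e^X$ and $\wh D=\max\{\widetilde D,e^{\wh X}\}$. Then
\begin{align*}
|1-D/\wh D|&\le e^{-\wh X}|\widetilde D-D|+|\wh X-X|\enspace,\\
|\log\wh D-\log D|&\le\big(e^{-\wh X}+e^{-X}\big)|\widetilde D-D|+|\wh X-X|\enspace.
\end{align*}
\end{lemma}

\begin{proof}
If $\wh D=\widetilde D$ or $\wh D\le D$, then $|\wh D-D|\le|\widetilde D-D|$. Both bounds then follow from $\wh D\ge e^{\wh X}$ and $D\ge e^X$. In the remaining case we have $e^X\le D<\wh D=e^{\wh X}$, so that $0\le1-D/\wh D\le\log(\wh D/D)\le\wh X-X$.
\end{proof}

Now fix $R_0,T\subseteq V$. Call $(\bfm,R)$ {\em admissible} if $R$ is the disjoint union of $R_0$ and a $T$-block $B$, and every open site lies in $T$ or is adjacent to $B$. All calls made by an admissible pair are admissible. Indeed, $B\cup\{v\}$ is a $T$-block, and every new open site is adjacent to $v$.

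For a $T$-block $B$, we consider the heaviest way of extending it:
\begin{align*}
\Phi(B)=\max\big\{\WM(B'\setminus B)\ :\ B'\supseteq B\text{ is a $T$-block}\big\}\enspace.
\end{align*}
Then $\Phi(B)\ge1$ and $\Phi(\emptyset)=\WW(T)$. Whenever $v\notin B$ and $B\cup\{v\}$ is a $T$-block, we have
\begin{align}\label{eq:phi}
\WM(v)\cdot\Phi(B\cup\{v\})\le\Phi(B)\enspace.
\end{align}

\begin{proposition}\label{prop:induction}
For every admissible $(\bfm,R_0\cup B)$ with $q$ open sites, and every integer $t$,
\begin{align*}
\big\|\wh c_t(\bfm,R_0\cup B)-c(\bfm,R_0\cup B)\big\|_2\le2^{-t+q/k}\cdot\Phi(B)\enspace.
\end{align*}
\end{proposition}

\begin{proof}
We use downward induction on $|R|$, where $R=R_0\cup B$. If $t\le0$, the error is at most $1$ by Lemma \ref{lem:cavity}(a). If $t\ge1$ and $q=0$, the error is zero by Lemma \ref{lem:cavity}(b). This covers $R=V$.

Otherwise, let $v$ be the first open site, and put $\eta=2^{-t}\Phi(B\cup\{v\})$ and $\WA=\WA(v)$. The pair $(\bfm+\bfn,R')$ has at most $q-1+k|\bfn|$ open sites, and $(\bfn,R')$ has at most $k|\bfn|$. The induction hypothesis gives
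\begin{align}
\big\|\wh c_{t-|\bfn|}(\bfm+\bfn,R')-c(\bfm+\bfn,R')\big\|_2&\le\eta\cdot2^{(q-1)/k}\cdot4^{|\bfn|}\enspace,\label{eq:numerr}\\
\big\|\wh c_{t-|\bfn|}(\bfn,R')-c(\bfn,R')\big\|_2&\le\eta\cdot4^{|\bfn|}\enspace.\label{eq:denerr}
\end{align}
The error in \eqref{eq:denerr} vanishes for $\bfn=0$, because $t\ge1$.

All correlators and estimates at $R'$ depend only on terms that avoid $R'$. Hence they are jointly independent of the couplings in $E(v,R)$, and Lemma \ref{lem:step} applies to the errors above, after scaling. Taking $u_a=\wh c_{t-1}(\bfe_a,R')$, we obtain
\begin{align}\label{eq:ND}
\big\|e^{-\wh X}(\wh N-N)\big\|_2\le\eta\,2^{(q-1)/k}e^{\WA/2} &&\text{and}&& \big\|e^{-\wh X}(\widetilde D-D)\big\|_2\le\eta\sqrt{e^{\WA}-1}\enspace.
\end{align}
Taking $u_a=0$ and keeping only the indices with $|\bfn|=1$, we obtain
\begin{align}\label{eq:X}
\big\|\wh X-X\big\|_2\le\eta\sqrt{e^{\WA}-1}\enspace.
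\end{align}

Write $c=c(\bfm,R)=N/D$, so that $\wh N/\wh D-c=(\wh N-N)/\wh D+c\,(D/\wh D-1)$. Since $|c|\le1$, moving to the closest point of $[-1,1]$ does not increase the error. By Lemma \ref{lem:floor},
\begin{align}\label{eq:pointwise}
|\wh c_t(\bfm,R)-c|\le e^{-\wh X}|\wh N-N|+e^{-\wh X}|\widetilde D-D|+|\wh X-X|\enspace.
\end{align}
We combine this with \eqref{eq:ND}, \eqref{eq:X} and $e^{\WA}-1\le\WA e^{\WA}$, to get
\begin{align*}
\|\wh c_t(\bfm,R)-c\|_2\le\eta\,2^{(q-1)/k}\,e^{\WA/2}\big(1+2\sqrt{\WA}\big)\le\eta\,2^{q/k}\,\WM(v)\enspace.
\end{align*}
By \eqref{eq:phi}, the last expression is at most $2^{-t+q/k}\Phi(B)$.
\end{proof}

Inequality \eqref{eq:accO} is the case $R_0=B=\emptyset$ and $\bfm=\bfe_o$ of Proposition \ref{prop:induction}.

For \eqref{eq:accD}, take $R_0=R$ and $T=\{v\}$. The pairs $(\bfn,R\cup\{v\})$ are admissible, with $B=\{v\}$. So \eqref{eq:denerr} holds with $\eta=2^{-t}\Phi(\{v\})$, and we get \eqref{eq:X} and the second bound in \eqref{eq:ND} as before. Choosing $u_a=c(\bfe_a,R\cup\{v\})$ in Lemma \ref{lem:step} gives the same bound for $e^{-X}(\widetilde D-D)$. Lemma \ref{lem:floor} now yields
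\begin{align*}
\big\|\log\wh D-\log D\big\|_2\le3\eta\sqrt{e^{\WA(v)}-1}\le3\eta\,\WM(v)\le3\cdot2^{-t}\,\WW(\{v\})\enspace.
\end{align*}
Here we used $\sqrt{e^{\WA}-1}\le\frac12\exp(\WA/2+2\sqrt{\WA})$ and then \eqref{eq:phi}. This proves Theorem \ref{thm:accuracy}. \hfill$\Box$

\section{Proof of Theorem \ref{thm:sampling}}

We sample the sites one at a time. Fix $i$, let $\Lambda=\{v_1,\dots,v_{i-1}\}$ and let $O=\sigma^z_{v_i}$. For $s\in\{\pm1\}^\Lambda$, let $\Pi_s$ be the projection onto the outcome $s$ at $\Lambda$. We insert $\Pi_s$ in every trace of Section \ref{sec:basic}, and mark the resulting quantities by a superscript $s$. Note that $Z^s_R=\tr(\Pi_se^{K_R})>0$. Under $p$, the conditional mean of the outcome at $v_i$ given $s$ is $c^s(\bfe_o,\emptyset)$.

\begin{lemma}\label{lem:pinned}
If all the $h_a$'s are diagonal, then Lemma \ref{lem:cavity} holds for the quantities with superscript $s$.
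\end{lemma}

The proof is in Section \ref{sec:cavity}. Let $\wh c^{\,s}_t$ be the recursion of Section \ref{sec:recursion}, with $w^s$ in place of $w$. Proposition \ref{prop:cost} holds for it, with the same proof.

The outcome $s$ is correlated with the couplings, so we have to change the norm. Let $\Exp_R$ denote expectation when we first draw the couplings, and then draw $s$ from $p_R(s)=Z^s_R/Z_R$. We claim that Proposition \ref{prop:induction} holds for $\wh c^{\,s}_t(\bfm,R)-c^s(\bfm,R)$ in the norm of $L^2(\Exp_R)$.

The cases $t\le0$ and $q=0$ are unchanged, and so is the pointwise bound \eqref{eq:pointwise}. In the induction step, Lemma \ref{lem:cavity}(c) and its version with superscript $s$ give
\begin{align*}
\frac{p_R(s)}{p_{R'}(s)}=\frac{D^s}{D}\le e^{-X}\sum_{\bfn}\frac{x^{\bfn}}{\bfn!}\,c^s(\bfn,R')=:G\enspace.
\end{align*}
Here $D$ and $X$ refer to the system without $\Pi_s$. Thus $\Exp_R[Y^2]\le\Exp_{R'}[GY^2]$ for every $Y$.

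The distribution $p_{R'}$ depends only on terms that avoid $R'$. So, under $\Exp_{R'}$, the couplings in $E(v,R)$ have their original law and are independent of $s$ and of all the other couplings. The induction hypothesis gives \eqref{eq:numerr} and \eqref{eq:denerr} in $L^2(\Exp_{R'})$. The factor $G$ has the form required by Lemma \ref{lem:step}, with $u'_a=c(\bfe_a,R')$ and $g_{\bfn}=c^s(\bfn,R')$. We therefore get \eqref{eq:ND} and \eqref{eq:X} in $L^2(\Exp_R)$, and the induction closes as before. This proves the claim.

The algorithm sets the outcome at $v_i$ to $+1$ with probability $(1+\wh c^{\,s}_t(\bfe_o,\emptyset))/2$, where $s$ lists the earlier outcomes. Let $\wh p_t$ be the law of its output. Couple it with an exact sample, site by site, up to the first disagreement. The claim and Proposition \ref{prop:light} give
\begin{align*}
\Exp\|\wh p_t-p\|_{\rm TV}\le\frac12\sum_{i=1}^n\Exp_\emptyset\big|\wh c^{\,s}_t(\bfe_o,\emptyset)-c^s(\bfe_o,\emptyset)\big|\le n2^{L-t}\enspace.
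\end{align*}
We finish with Markov's inequality and the same choice of $t$ as in the proof of Theorem \ref{thm:main}. \hfill$\Box$

\section{Remaining Proofs}

\subsection{Proofs of Lemmas \ref{lem:cavity} and \ref{lem:pinned}}\label{sec:cavity}

\begin{proof}[Proof of Lemma \ref{lem:cavity}]
(a) The trace in \eqref{eq:corr} is real for real $z$, so the correlator is real. List the terms of $\bfm$, with multiplicities, as $a_1,\dots,a_j$. By Duhamel's formula,
\begin{align*}
Z_R\,c(\bfm,R)=\sum_\pi\int\tr\Big(O^{m_o}e^{\theta_0K_R}h_{a_{\pi(1)}}e^{\theta_1K_R}\cdots h_{a_{\pi(j)}}e^{\theta_jK_R}\Big)\,d\theta_1\cdots d\theta_j\enspace.
\end{align*}
The sum is over the $j!$ permutations. The integral is over $\theta_i\ge0$ with $\theta_0+\dots+\theta_j=1$, a region of volume $1/j!$. By H\"older's inequality for Schatten norms, each trace has absolute value at most $\prod_iZ_R^{\theta_i}=Z_R$.

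(b) If $S(\bfm)\subseteq R$, then no term of $K_R$ meets $S(\bfm)$. Set $z_a=0$ whenever $m_a=0$. The exponent in \eqref{eq:corr} is then the sum of an operator on $S(\bfm)$ and an operator on its complement. The trace factorises, and the factor from the complement cancels against the same factor of $Z_R$.

(c) We have $K_R=K_{R'}+\sum_{a\in E(v,R)}x_ah_a$, and the trace in \eqref{eq:corr} is an entire function of $z$. Its Taylor expansion gives $Z_R\,c(\bfm,R)=Z_{R'}N$. For $\bfm=0$ this reads $Z_R=Z_{R'}D$. Finally, $K\mapsto\log\tr e^K$ is convex on Hermitian matrices. Comparing it with its tangent at $K_{R'}$ gives $\log Z_R\ge\log Z_{R'}+X$, which is the Peierls-Bogoliubov inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pinned}]
As $\Pi_s$ is a product operator that commutes with $O$, the proofs of (b), of the identities in (c), and of reality are unchanged. It remains to show the bound in (a) and the convexity used in (c).

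Conjugation by diagonal one-site unitaries fixes $\Pi_s$, $O$ and every $h_a$. So we may assume that the off-diagonal entries of every $-\beta f_v$ are non-negative. Then $e^{K_V/M}$ has non-negative entries for every integer $M\ge1$. Expanding in the computational basis gives
\begin{align*}
\tr\Big(O^{m_o}\Pi_s\big(e^{K_V/M}e^{\sum_ay_ah_a/M}\big)^M\Big)=\sum_\omega\nu(\omega)\,O(\omega)^{m_o}\exp\Big(\sum\nolimits_ay_a\bar h_a(\omega)\Big)\enspace.
\end{align*}
Here $\omega$ ranges over sequences of $M$ basis vectors, $\nu(\omega)\ge0$ and $|O(\omega)|\le1$. Also, $\bar h_a(\omega)\in[-1,1]$ is the average of $h_a$ along $\omega$.

For real $y$, every derivative of this sum is bounded in absolute value by the sum with $m_o=0$. The logarithm of the latter is convex in $y$. Trotter's formula converges locally uniformly for complex $y$, so both properties persist as $M\to\infty$.
\end{proof}

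\subsection{Proof of Proposition \ref{prop:cost}}\label{sec:cost}

We first count the calls with positive budget. A call at depth $j$ is specified by $j$ choices. Each choice consists of a multi-index $\bfn$ and one bit, which says whether we enter $\wh N$ or $\widetilde D$. The calls for $\wh X$ are among those for $\widetilde D$.

Along a path, the numbers $|\bfn|$ sum to less than $t$. Every removed site lies in $T$ or in a term chosen earlier, so $j\le|T|+kt$. The removed sites form a $T$-block, so their degrees sum to at most $d(j+|T|L)$.

Make the choices at random. Take the bit uniform, and take the entries of $\bfn$ independent with $\Pr[n_a=i]=(1-\zeta)\zeta^i$, where $\zeta=1/(2d)$. Since $1-\zeta\ge e^{-1/d}$, any given call at depth $j$ is reached with probability at least $2^{-j}e^{-j-|T|L}(2d)^{-t}$. These events are disjoint for fixed $j$. Hence the total number of calls is at most $(2d)^t\exp(O(kt+|T|(L+1)))$.

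Next we compute $w(\bfm)$. List the terms of $\bfm$, with multiplicities, as $a_1,\dots,a_l$, where $l<t$. Let $K=-\beta\sum_{v\in S(\bfm)}f_v$, which acts on at most $|T|+kt$ sites. We need the coefficient of $z_1\cdots z_l$ in $\exp(K+\sum_iz_ih_{a_i})$. Replace $z_i$ by the matrix $|1\rangle\langle0|$ on the $i$-th of $l$ auxiliary qubits. These matrices commute and square to zero. The coefficient is therefore the block $\langle1\cdots1|\cdot|0\cdots0\rangle$ of a single matrix exponential. That matrix has dimension at most $2^{|T|+(k+1)t}$ and norm at most $\size+t$. Its Taylor series gives $w(\bfm)$ to $b$ bits in time polynomial in the dimension, $\size$ and $b$.

Finally, we account for rounding. In step (3) all inputs lie in $[-1,1]$, we have $\wh D\ge e^{-\size}$, and the coefficients $|x^{\bfn}|/\bfn!$ sum to at most $e^{\size}$. So the output of the step, as well as $\log\wh D$, is $e^{O(\size)}$-Lipschitz in the maximum norm of the inputs. The depth is at most $n$, so $O(n\size+t)$ bits of precision per call suffice. \hfill$\Box$

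\subsection{Proof of Theorem \ref{thm:sparse}}\label{sec:sparse}

Let $\mathrm{e}(B)$ be the number of hyperedges that meet $B$. Fix a site $v$ and run the following exploration, in which initially only $v$ is marked.

At step $i$, process the first marked site $u$ that has not been processed. Reveal the hyperedges that contain $u$ and no previously processed site, and let $\xi_i$ be their number. Mark each unmarked site of these hyperedges independently with probability $1/(k+1)$. Stop when all marked sites are processed, and put $\xi_i=0$ from then on.

Fix the hypergraph and a connected set $B\ni v$ of size $b$. Consider the run in which a site gets marked exactly when it belongs to $B$. This run processes precisely the sites of $B$, and it has $\xi_1+\dots+\xi_b=\mathrm{e}(B)$. Its probability is at least
\begin{align*}
(k+1)^{-b}\Big(1-\frac1{k+1}\Big)^{k\,\mathrm{e}(B)}\ge(k+1)^{-b}\exp(-\mathrm{e}(B))\enspace.
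\end{align*}
Different sets give different runs. Moreover, given the past, each $\xi_i$ is dominated by a binomial variable of mean $d$. Averaging over the hypergraph as well, we get
\begin{align*}
\Exp\sum\nolimits_B\exp(\mathrm{e}(B))\le(k+1)^b\,\Exp\exp\big(2(\xi_1+\dots+\xi_b)\big)\le\big((k+1)e^{7d}\big)^b\enspace,
\end{align*}
where the sum is over the connected sets of size $b$ that contain $v$.

Apply Markov's inequality and a union bound over $v$ and $b$. With probability at least $1-1/n$, every connected $B$ satisfies
\begin{align*}
\mathrm{e}(B)\le(7d+\log(2k+2))\,|B|+2\log n\le5kd\,(|B|+\log n)\enspace.
\end{align*}
The theorem follows, since $\sum_{u\in B}\deg(u)\le k\,\mathrm{e}(B)$. \hfill$\Box$

\subsection{Optimality of the scale in Theorem \ref{thm:decay}}\label{sec:optimal}

Consider the classical zero-field Edwards-Anderson model with Gaussian couplings on a $D$-dimensional torus of side at least $24$. Here $k=2$, $d=2D$ and $L=0$. Put $C(u,v)=\Exp\langle\sigma^z_u\sigma^z_v\rangle^2$. For sites at distance $12$, part (2) of Theorem \ref{thm:decay} with $r=5$ asserts that $C(u,v)\le(3/8)^2$.

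By symmetry, $C$ takes the same value $C_1$ on all edges. Gaussian integration by parts gives $-\Exp\langle H\rangle=\beta(1-C_1)nd/2$. On the other hand, $-\Exp\langle H\rangle$ is at most the expected maximum of $2^n$ centred Gaussians of variance $nd/2$, which is at most $n\sqrt{d\log2}$. Hence $1-C_1\le2/(\beta\sqrt d)$.

Let $\tau$ be the site-wise product of two independent samples for the same couplings. Then $1-C(u,v)=2\Pr[\tau_u\ne\tau_v]$, which satisfies the triangle inequality. At distance $12$ we get $C(u,v)\ge1-24/(\beta\sqrt d)$. For $\beta\ge48/\sqrt d$ this is at least $1/2$, so the conclusion of Theorem \ref{thm:decay} fails.

\end{document}
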